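\documentclass{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cD}{\mathcal D}

\title{Systems of Diagonal Cubic Forms below the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Hasse principle and weak approximation for systems of $r$ diagonal cubic equations in general position in $s\geq(6-c)r$ variables, where $c>0$ is an absolute constant and $r$ is large. The best previous condition, $s>6r$, is the square-root barrier of the circle method. The additional cancellation comes from a higher order uniformity property of cubic Weyl sums in the frequency variable.
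\end{abstract}

\section{Introduction}
Let $1\le r<s$ and let $a_1,\dots,a_s\in\Z^r$. We study the system of $r$ cubic equations
\begin{equation}\label{system}
a_1x_1^3+\cdots+a_sx_s^3=0.
\end{equation}
The vectors $a_j$ are always assumed to be in \emph{general position}: any family of at most $r$ of them is linearly independent. A nonzero solution then has at least $r+1$ nonzero coordinates and is therefore nonsingular. Thus \eqref{system} defines a smooth variety $X\subset\mathbb P^{s-1}$.

Br\"udern and Wooley proved in \cite{BW16} that $X$ satisfies the Hasse principle when
\begin{equation}\label{barrier}
s>6r.
\end{equation}
The subject goes back to Davenport and Lewis \cite{DL}, who needed $s\ge 27r^2\log 9r$. The conditions $s>7r$ and $s\ge 6r+3$ were reached in \cite{BC} and \cite{BW02}, and the cases $r=1$ and $r=2$ of \eqref{barrier} are in \cite{Baker} and \cite{BW07}.

Condition \eqref{barrier} is described in \cite{BW16} as the theoretical limit of the circle method. Indeed, write $\gamma_j(\alpha)=a_j\cdot\alpha$ and $f(\theta)=\sum_{|x|\le P}e(\theta x^3)$. The number of solutions with $|x_j|\le P$ is
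\[\int_{\T^r}f(\gamma_1(\alpha))\cdots f(\gamma_s(\alpha))\,d\alpha,\]
and its expected order is $P^{s-3r}$. Since $f$ has mean square of order $P$, one cannot hope to bound the minor arcs in absolute value by less than $P^{s/2}$. This exceeds $P^{s-3r}$ when $s<6r$.

The barrier has been crossed for equations of special shape. Examples are certain pairs of diagonal cubics in eleven variables \cite{BW14}, the equations for lines on an affine diagonal hypersurface \cite{Woo23}, and a singular cubic fourfold \cite{BMW}. To our knowledge it has not been crossed for general systems \eqref{system}, for any value of $r$. We do so here for all large $r$.

\begin{theorem}\label{th1}
There are absolute constants $c>0$ and $r_0$ such that $X$ satisfies the Hasse principle and weak approximation whenever $r\ge r_0$ and
\[s\ge(6-c)r.\]
\end{theorem}

By the Chinese remainder theorem, this is a consequence of the following lower bound, which has the expected order of magnitude.

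\begin{theorem}\label{th2}
Let $r,s$ be as in Theorem \ref{th1}. Let $m\ge1$, $x^*\in\Z^s$, $0<\tau\le\frac12$, and let $\xi\in(-\frac12,\frac12)^s$ be a nonzero real solution of \eqref{system}. Suppose that for every prime $p$ there is a nonzero solution in $x^*+m\Z_p^s$. Then, for large $P$, the number of solutions $x\in\Z^s$ with
\[x\equiv x^*\pmod m,\qquad \max_j|x_j/P-\xi_j|\le\tau\]
is $\gg P^{s-3r}$.
\end{theorem}

\begin{remark}
The constants are effective, but $c$ is very small and $r_0$ is very large. We do not lower the number of variables for small $r$. Some variables are restricted to integers with prescribed factors, so we do not obtain an asymptotic formula for the number of all solutions.
\end{remark}

The cancellation on the minor arcs is measured by the following norms. A function is called \emph{$1$-bounded} if its modulus is at most $1$.

\begin{definition}
For an integrable function $F$ on a compact abelian group $G$, the \emph{cut norm} of order $d$ is
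\[\|F\|_{\Box^d}=\sup\Big|\E_{y\in G^d}F(y_1+\cdots+y_d)\prod_{l=1}^db_l(y)\Big|,\]
where each $b_l$ is $1$-bounded and does not depend on $y_l$.
\end{definition}

\begin{theorem}\label{th3}
For every $d\ge3$ there are $\beta>0$ and $\eta_1,\dots,\eta_{d-2}>0$, with $\sum\eta_n\le\frac14$, such that the following holds for large $P$. Let $P^{\eta_n/2}\le U_n\le P^{\eta_n}$, $Y\ge P^{1/2}$ and $YU_1\cdots U_{d-2}\le P$. For any sets of integers $\mathcal U_n\subset[1,U_n]$ and $\mathcal Y\subset[-Y,Y]\setminus\{0\}$, the sum
\[g(\theta)=\sum_{y\in\mathcal Y}\ \sum_{u_1\in\mathcal U_1}\cdots\sum_{u_{d-2}\in\mathcal U_{d-2}}e\big(\theta(yu_1\cdots u_{d-2})^3\big)\]
satisfies $\|g\|_{\Box^d}\le P^{-2\beta}(YU_1\cdots U_{d-2})^{1/2}$.
\end{theorem}

This is a power saving over the square root of the number of terms. It controls the points $\alpha$ at which the Weyl sums have their typical size $P^{1/2}$. For points where they are larger, the classical mean value estimates have no room to spare at $s=6r$, and we need a strictly better bound. We obtain it by integrating a nonnegative weight in two ways. Counting solutions gives its total mass. Uniformity shows that the typical points already carry nearly all of this mass, which leaves little for the others.

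Theorem \ref{th3} is proved by degree lowering in the manner of Peluse and Prendiville \cite{Peluse,PP}, which builds on Gowers \cite{Gowers}. We combine it with the bilinear argument of K\'atai \cite{Katai} and Bourgain, Sarnak and Ziegler \cite{BSZ}, used for higher order norms by Frantzikinakis and Host \cite{FH}. Polynomial bounds for the resulting kind of correlation were obtained by Manners \cite{Manners} when the coefficients are fixed. Our coefficients are powers of $P$, and we need a different argument. The elimination of equations by the divisor bound comes from \cite{BW02,BW16}. Other sources are indicated where they are used.

Section 2 collects properties of cut norms, and Section 3 proves Theorem \ref{th3}. In Section 4 we choose the exponential sums and prove three estimates for them. Section 5 contains the large value estimate. In Section 6 we apply the circle method and prove Theorem \ref{th2}.

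We write $e(x)=e^{2\pi ix}$, $\T=\R/\Z$, and $\E$ for the average with respect to Haar measure. The parameter $P$ is always large, and $A\lessapprox B$ means $A\ll_\varepsilon P^\varepsilon B$ for all $\varepsilon>0$. Implicit constants may depend on all fixed data, but an $O(1)$ \emph{in an exponent} depends only on the order of the cut norm. We often use that any $r$ of the variables $\gamma_j(\alpha)$ are independent and uniformly distributed on $\T$.

\section{Cut norms and tensor products}
In this section we show that cut norms control integrals over $\T^r$, and that a power saving in a cut norm is multiplied under tensor products.

Cut norms are translation invariant, and
\begin{equation}\label{basic}
\|F\|_{\Box^d}\le\|F\|_1,\qquad\|F\|_{\Box^1}=|\E F|,\qquad\|F\|_{\Box^2}\le\sup|\hat F|.
\end{equation}
On $\T$ we have $\|F(q\,\cdot)\|_{\Box^d}\le\|F\|_{\Box^d}$ for integers $q\ge1$. To see this, write $y_l=(z_l+k_l)/q$ with $z_l\in[0,1)$ and fix the integers $k_l$.

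Let $\mathcal C$ denote complex conjugation. For $b_l$ as in the definition, $d$ applications of Cauchy--Schwarz give
\begin{equation}\label{box}
\Big|\E_yH(y)\prod_lb_l(y)\Big|^{2^d}\le\E_{y^0,y^1}\prod_{\omega\in\{0,1\}^d}\mathcal C^{|\omega|}H(y_1^{\omega_1},\dots,y_d^{\omega_d}).
\end{equation}
In particular $\|F\|_{\Box^d}$ is at most the Gowers norm $\|F\|_{U^d}$, which is multiplicative on tensor products.

Finally, suppose that $b_l(\theta,h)$ is $1$-bounded and depends only on $\theta+h_l$ and $(h_k)_{k\ne l}$. The substitution $\theta=y_0+\cdots+y_n$, $h_l=-y_l$ gives
\begin{equation}\label{cyl}
\E_{h\in G^n}\Big|\E_\theta F(\theta)\prod_{l=1}^nb_l(\theta,h)\Big|\le\|F\|_{\Box^{n+1}}.
\end{equation}
A function of $\theta+\omega\cdot h$, with $\omega\in\{0,1\}^n\setminus\{0\}$, has this form for any $l$ such that $\omega_l=1$.

The first lemma is a generalized von Neumann inequality. We write $\gamma_D=(\gamma_j)_{j\in D}$.

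\begin{lemma}\label{vN}
Let $d\ge2$, and let $D,J_1,\dots,J_d$ be disjoint sets of indices with $|D|+|J_l|\le r$ for all $l$. For $F\in L^1(\T^D)$, $1$-bounded functions $b_l$ on $\T^{J_l}$, and $\nu\in\Z^r$,
\[\Big|\int_{\T^r}F(\gamma_D(\alpha))\prod_lb_l(\gamma_{J_l}(\alpha))\,e(\nu\cdot\alpha)\,d\alpha\Big|\le\|F\|_{\Box^d}.\]
\end{lemma}
\begin{proof}
By general position there are linear maps $M_l:\R^D\to\R^r$ with $\gamma_D\circ M_l=\mathrm{id}$ and $\gamma_{J_l}\circ M_l=0$. Replace $\alpha$ by $\alpha+\sum_lM_ly_l$ and average over $y_l\in[0,1)^D$. For fixed $\alpha$, the factor $b_l$ does not depend on $y_l$, and the character is a product of functions of one $y_l$ each. The average in $y$ is therefore at most $\|F(\gamma_D(\alpha)+\cdot)\|_{\Box^d}$.
\end{proof}

Our functions are controlled in $L^2$ but not in $L^\infty$. We therefore truncate after each use of Cauchy--Schwarz, as in the densification argument of \cite{CFZ}.

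\begin{lemma}\label{trunc}
Let $0<\delta\le\frac12$, $|F|\le\Lambda$, $\|\Lambda\|_2\le1/\delta$ and $\|F\|_{\Box^d}\ge\delta$. For $0\le n<d$ there are functions $F_\omega$, $\omega\in\{0,1\}^n\setminus\{0\}$, each equal to $F\1_{\Lambda\le T_\omega}$ or its conjugate with $T_\omega\le\delta^{-O(1)}$, such that
\[\E_{h\in G^n}\Big\|F\prod_{\omega\ne0}F_\omega(\cdot+\omega\cdot h)\Big\|_{\Box^{d-n}}\ge\delta^{O(1)}.\]
\end{lemma}
\begin{proof}
Duplicating one variable by Cauchy--Schwarz gives
\[\|H\|_{\Box^{j+1}}^2\le\E_z\|H\,\overline{H(\cdot+z)}\|_{\Box^j}.\]
Assume the statement for $n<d-1$, and apply this with $H=Fb$, where $b=\prod F_\omega(\cdot+\omega\cdot h)$. In the conjugated factor replace $F$ by $F\1_{\Lambda\le T}$. By \eqref{basic}, the error is at most
\[\|b\|_\infty^2\|F\|_1\|F\1_{\Lambda>T}\|_1\le\delta^{-O(1)}/T.\]
Averaging in $h$ and taking for $T$ a large power of $1/\delta$ gives the statement for $n+1$.
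\end{proof}

For bounded functions, the next lemma is of the same type as the XOR lemmas of \cite{VW}.

\begin{lemma}\label{tensor}
For every $d$ there is $c_d>0$ with the following property. Fix $t\ge1$ and $\beta>0$. If $F_1,\dots,F_t$ satisfy $\|F_j\|_{L^2(\T)}\ll1$ and $\|F_j\|_{\Box^d}\le P^{-\beta}$, then
\[\|F_1\otimes\cdots\otimes F_t\|_{\Box^d}\le P^{-c_d\beta t}.\]
\end{lemma}
\begin{proof}
Suppose not, and put $\delta=P^{-c_d\beta t}$. Let $\Lambda_j$ be the least power of two that is at least $\max(1,|F_j|)$. Apply Lemma \ref{trunc} with $\Lambda=\bigotimes\Lambda_j$ and $n=d-1$. Splitting according to the values of the $\Lambda_j$, each $F_\omega$ is a sum of $\lessapprox1$ tensor products of $1$-bounded functions, with coefficients at most $\delta^{-O(1)}$. For tensor products the average factors over $j$, and \eqref{cyl} bounds each factor by $P^{-\beta}$. Hence $\delta^{O(1)}\lessapprox P^{-\beta t}$, which is false if $c_d$ is small.
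\end{proof}

\section{Uniformity of Weyl sums with factorable coefficients}
In this section $G=\Z/N\Z$, where $N$ is a prime with $P^{10}\le N\le2P^{10}$, and $e_N(x)=e(x/N)$. We first deduce Theorem \ref{th3} from the following proposition.

\begin{proposition}\label{lower}
For every $n\ge1$ there are $\epsilon_n,C_n>0$ with the following property. Fix $\eta>0$ and let $P^\eta\le U\le P$. Let $F_0$ be a function on $G$ with $\|F_0\|_2\lessapprox1$, whose Fourier transform is supported on $0<|\nu|\le P^3$. For a set of integers $\mathcal U\subset[1,U]$ put
\[F(\theta)=U^{-1/2}\sum_{u\in\mathcal U}F_0(u^3\theta).\]
If $\|F\|_{\Box^{n+2}}\ge U^{-\epsilon_n}$, then $\|F\|_{\Box^{n+1}}\ge U^{-C_n}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th3}]
Put
\[F^{(0)}(\theta)=Y^{-1/2}\sum_{y\in\mathcal Y}e_N(\theta y^3),\qquad F^{(n)}(\theta)=U_n^{-1/2}\sum_{u\in\mathcal U_n}F^{(n-1)}(u^3\theta).\]
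The divisor bound gives $\|F^{(n)}\|_2\lessapprox1$, and \eqref{basic} gives $\|F^{(0)}\|_{\Box^2}\le P^{-1/4}$.

Suppose that $\|F^{(n-1)}\|_{\Box^{n+1}}\le P^{-b}$, and choose $\eta_n=\min(\frac{b}{C_n+1},\frac1{4d})$. Then $\|F^{(n)}\|_{\Box^{n+1}}\le U_n^{1/2}P^{-b}<U_n^{-C_n}$. Proposition \ref{lower} now gives $\|F^{(n)}\|_{\Box^{n+2}}\le P^{-\epsilon_n\eta_n/2}$. By induction we obtain a power saving for $\|F^{(d-2)}\|_{\Box^d}$.

To pass to $\T$, write $y_l=k_l/N+z_l$ with $0\le z_l<1/N$, and fix the $z_l$. Since $|g'|\ll P^4$, the cut norm of $g$ on $\T$ exceeds that of $k\mapsto g(k/N)$ on $G$ by at most $O(P^{-6})$.
\end{proof}

\subsection{Negligible functions and dual functions}
The frequencies that appear in the proof of Proposition \ref{lower} are only known on small sets. The following notion turns such information into statements that hold at every point, and which can therefore be added.

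\begin{definition}
Let $Z=Z_1\times\cdots\times Z_n$ be a product of finite abelian groups. A function $L:Z\to G$ is of \emph{lower order} if it is a sum of functions, each independent of one of the $n$ variables. A function $\zeta:Z\to G$ is \emph{$T$-negligible} if there is a random function $L$ of lower order such that
\[\Pr\big(L(x)=\zeta(x)\big)\ge1/T\qquad\text{for every }x\in Z.\]
\end{definition}

Taking independent random functions, we see that the sum of a $T$-negligible and a $T'$-negligible function is $TT'$-negligible. Being $T$-negligible is preserved by multiplication by scalars, and by composition with maps that act on each of the $n$ variables separately.

\begin{lemma}\label{correct}
Suppose that $\zeta(\cdot+z)-\zeta$ is $T$-negligible for every $z\in Z$, and that $\zeta$ agrees with a function $L$ of lower order on a set of density at least $1/T$. Then $\zeta$ is $T^2$-negligible.
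\end{lemma}
\begin{proof}
Choose $z$ uniformly, and then a random function $L_z$ associated with $\zeta(\cdot+z)-\zeta$. For each $x$ we have $L(x+z)-L_z(x)=\zeta(x)$ with probability at least $T^{-2}$.
\end{proof}

For $\psi:G^n\to G$ we write
\[\partial_y\psi(h)=\sum_{\omega\in\{0,1\}^n}(-1)^{n-|\omega|}\psi(h_1+\omega_1y_1,\dots,h_n+\omega_ny_n).\]
For fixed $h$, the functions $y\mapsto\partial_y\psi(h)$ and $y\mapsto\psi(h+y)$ differ by a function of lower order.

A \emph{dual function} with domain $\Omega\subset G^n$ and frequency $\psi$ is a function
\begin{equation}\label{dual}
\cD(\theta)=\E_{h\in G^n}\1_\Omega(h)\,\chi(h)\,e_N(\psi(h)\theta)\prod_{\omega\ne0}b_\omega(\theta+\omega\cdot h),
\end{equation}
where $\chi$ and the $b_\omega$ are $1$-bounded. If $a\ne0$, then $\cD(a\theta+t)$ is a dual function with frequency $h\mapsto a\psi(ah)$.

\begin{lemma}\label{correlation}
Let $\cD,\cD'$ be dual functions with domains $\Omega,\Omega'$ and frequencies $\psi,\psi'$. For a proportion at least $|\E\,\cD\overline{\cD'}|^{2^n}$ of the triples $(h,h',y)\in(G^n)^3$, we have
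\[h+y\in\Omega,\qquad h'+y\in\Omega',\qquad\partial_y\psi(h)=\partial_y\psi'(h').\]
\end{lemma}
\begin{proof}
Expand $\E\,\cD\overline{\cD'}$ as an average in $(\theta,h,h')$. Replace these variables by $(\theta-\sum_ly_l,\,h+y,\,h'+y)$ and average over $y\in G^n$. Each factor $b_\omega$ or $b'_\omega$ is independent of some $y_l$, so \eqref{box} removes all of them. The variable $\theta$ now appears only in the factor
\[e_N\big(\pm\theta\,[\partial_{y^1-y^0}\psi(h+y^0)-\partial_{y^1-y^0}\psi'(h'+y^0)]\big).\]
Average in $\theta$, and bound the factors $\chi,\chi'$ and the other phases by $1$.
\end{proof}

We also use the graph form of the Balog--Szemer\'edi--Gowers theorem \cite[Corollary 6.20]{TV}. It states that if $\Gamma\subset A\times B$ has density at least $\delta$, where $\delta\le\frac12$, then there are $A'\subset A$ and $B'\subset B$ of densities at least $\delta^{O(1)}$ such that every point of $A'$ is joined to every point of $B'$ by at least $\delta^{O(1)}|A||B|$ paths of length three.

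\subsection{Proof of Proposition \ref{lower}}
Put $\delta=U^{-\epsilon_n}$, with $\epsilon_n$ to be chosen small. Any quantity $\lessapprox1$ is at most $1/\delta$. In particular $\|F\|_2\le1/\delta$, by the divisor bound.

We write $\zeta\equiv\zeta'$ if $\zeta-\zeta'$ is $U^{O(1)}$-negligible. This relation will be used a number of times that depends only on $n$. We call $\zeta$ \emph{stable} if $\zeta(\cdot+z)\equiv\zeta$ for all $z$. Stability is preserved by linear combinations, and by composition with affine maps acting on each variable separately. By Lemma \ref{correct}, a stable function that agrees with a function of lower order on a set of density $U^{-O(1)}$ is $\equiv0$.

\medskip\noindent\textbf{Step 1: the frequency function.}
By Lemma \ref{trunc} and \eqref{basic}, there are $1$-bounded $b_\omega$, a unimodular $\chi$, a function $\psi:G^n\to G$, and a set $\Omega_0\subset G^n$ of density at least $\delta^{O(1)}$, such that
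\begin{equation}\label{large}
\chi(h)\,\E_\theta F(\theta)e_N(\psi(h)\theta)\prod_{\omega\ne0}b_\omega(\theta+\omega\cdot h)\ge\delta^{O(1)}\qquad(h\in\Omega_0).
\end{equation}
Let $\cD_\Omega$ be the function \eqref{dual} with these data. Whenever $\Omega\subset\Omega_0$ has density at least $\delta^{O(1)}$, we get
\begin{equation}\label{FD}
\E F\cD_\Omega\ge\delta^{O(1)},\qquad\text{and hence}\qquad\|\cD_\Omega\|_2\ge\delta^{O(1)}.
\end{equation}

\medskip\noindent\textbf{Step 2: making $\psi$ stable.}
Apply Lemma \ref{correlation} with $\cD=\cD'=\cD_{\Omega_0}$. For each value of $z=h'-h$, fix the $h$ with the most admissible $y$, and put $x=h+y$. This gives functions $L_z$ of lower order such that the graph
\[\Gamma=\{(x,x+z)\in\Omega_0\times\Omega_0:\ \psi(x+z)-\psi(x)=L_z(x)\}\]
has density at least $\delta^{O(1)}$ in $G^n\times G^n$. Along a reversed edge, the increment $\psi(x+z)-\psi(x)$ equals $-L_{-z}(x+z)$, which is also of lower order in $x$.

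By the theorem quoted above, there is $\Omega\subset\Omega_0$ of density at least $\delta^{O(1)}$ in which any two points are joined by at least $\delta^{O(1)}N^{5n}$ walks of length six. Given $z$, choose $z_1+\cdots+z_6=z$ at random, and add the six functions of lower order corresponding to these steps. We obtain a random function $L_z^*$ of lower order with
\[\Pr\big(L_z^*(x)=\psi(x+z)-\psi(x)\big)\ge\delta^{O(1)}\qquad\text{whenever }x,x+z\in\Omega.\]

A random choice shows that $G^n$ is covered by at most $\delta^{-O(1)}$ translates $\Omega-t$, and we include $t=0$ among them. For each $x$ select one of these $t(x)$ with $x+t(x)\in\Omega$, taking $t(x)=0$ on $\Omega$. Redefine $\psi(x)$ to be $\psi(x+t(x))$. This changes nothing on $\Omega$.

The new function $\psi$ is stable. Indeed, choose $t,t'$ at random among the translates and consider $L^*_{z+t'-t}(x+t)$. With probability at least $\delta^{O(1)}$ we have $t=t(x)$ and $t'=t(x+z)$, and the value is $\psi(x+z)-\psi(x)$. From now on $\cD=\cD_\Omega$.

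\medskip\noindent\textbf{Step 3: additivity.}
For $\mathbf a\in G^{n+1}$ put
\[\psi_{\mathbf a}(h)=a_0\psi(a_1h_1,\dots,a_nh_n),\]
and let $[a]=(a,\dots,a)$. Then $(\psi_{\mathbf a})_{\mathbf b}=\psi_{\mathbf{ab}}$, and these operations respect $\equiv$. We claim that $\psi_{\mathbf a}$ is additive in each $a_l$ modulo $\equiv$. This is clear for $l=0$, and by symmetry it suffices to treat $l=1$.

Write $h=(h_1,\tilde h)$ and $y=(y_1,\tilde y)$. Apply Lemma \ref{correlation} to $\cD$ and itself, and fix $\tilde h$ and $h'$ by pigeonholing. Regard the pair $(h_1,y_1)$ as the first variable of $Z=G^2\times G\times\cdots\times G$. On a subset of $Z$ of density at least $\delta^{O(1)}$, the stable function
\[\psi(h_1+y_1,\tilde h+\tilde y)-\psi(h_1,\tilde h+\tilde y)-\psi(h'+y)\]
agrees with a function of lower order. It is therefore $\equiv0$. Removing the translations by stability, we get
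\[\psi(h_1+y_1,\tilde y)\equiv\psi(h_1,\tilde y)+\psi(y_1,\tilde y)\quad\text{on }Z.\]
The substitution $(h_1,y_1)=(at,a't)$ proves the claim.

\medskip\noindent\textbf{Step 4: invariance under many dilations.}
For $u\in\mathcal U$ consider the vector $v_u=(\hat\cD(u^3\nu))_{0<|\nu|\le P^3}$. Since $|u^3\nu|<N/2$, the divisor bound gives $\sum_u\|v_u\|^2\lessapprox1$. By \eqref{FD}, Parseval's identity and Cauchy--Schwarz,
\[\sum_{u,u'}|\langle v_u,v_{u'}\rangle|\ge\Big\|\sum_uv_u\Big\|^2\ge\delta^{O(1)}U.\]
The pairs with $|\langle v_u,v_{u'}\rangle|<U^{-2}$ contribute at most $1$. If there are $R$ other pairs, they contribute at most $R^{1/2}\sum\|v_u\|^2$. Thus $R\ge\delta^{O(1)}U^2$. So there are $u_0$ and $\mathcal U'\subset\mathcal U$ with $|\mathcal U'|\ge\delta^{O(1)}U$ and $|\langle v_u,v_{u_0}\rangle|\ge U^{-2}$ for all $u\in\mathcal U'$.

The Fourier coefficients of the indicator of $0<|\nu|\le P^3$ have $\ell^1$ norm $O(\log N)$. Expanding this indicator, we find for each $u\in\mathcal U'$ some $t\in G$ with
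\[\big|\E_\theta\,\cD(u^{-3}\theta+t)\,\overline{\cD(u_0^{-3}\theta)}\big|\ge U^{-3}.\]
By Lemma \ref{correlation}, there are $h,h'$ such that the stable function
\[y\mapsto\psi_{[u^{-3}]}(h+y)-\psi_{[u_0^{-3}]}(h'+y)\]
agrees with a function of lower order on a set of density $U^{-O(1)}$. Hence $\psi_{[u^{-3}]}\equiv\psi_{[u_0^{-3}]}$. Comparing two elements $u,u'$ of $\mathcal U'$ and applying $[u^3u'^3]$, we conclude that
\begin{equation}\label{invariance}
\psi_{[u^3]}\equiv\psi_{[u'^3]}\qquad(u,u'\in\mathcal U').
\end{equation}

\medskip\noindent\textbf{Step 5: an algebraic identity.}
Let $\kappa_0=3(n+1)$ and $k=\kappa_0(4\kappa_0)^{n+1}$. For $0\le l\le n$ take variables $X^{(l)}=(X_0^{(l)},\dots,X_k^{(l)})$, and for $\omega\in\{0,1\}^k$ put
\[E_\omega=\prod_{l=0}^n\Big(X_0^{(l)}+\sum_{i=1}^k\omega_iX_i^{(l)}\Big)^3-\prod_{l=0}^n\big(X_0^{(l)}\big)^3.\]
These polynomials have no common complex zero with all coordinates nonzero. Indeed, at such a zero put $z_i^{(l)}=X_i^{(l)}/X_0^{(l)}$. The polynomial $\prod_l(1+\omega\cdot z^{(l)})^3$ in $\omega$ has degree $\kappa_0$ and is constant on $\{0,1\}^k$. Taking differences, its coefficient of $\prod_{i\in I}\omega_i$ vanishes for every set $I$ of $\kappa_0$ indices.

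By pigeonholing we can choose $I$ so that, for each $l$, the arguments of the $z_i^{(l)}$ with $i\in I$ lie in an arc of length $\pi/(2\kappa_0)$. The coefficient is a positive combination of products $\prod_{i\in I}z_i^{(l(i))}$ in which each value of $l$ occurs three times. These products lie in a sector of angle $\pi/2$, so the coefficient is not zero. This is a contradiction.

By the Nullstellensatz, there are positive integers $b,e$ and integer polynomials $A_\omega$, depending only on $n$, such that
\begin{equation}\label{null}
b\Big(\prod_{i,l}X_i^{(l)}\Big)^e=\sum_\omega A_\omega E_\omega.
\end{equation}

\medskip\noindent\textbf{Step 6: conclusion.}
Choose $\epsilon_n$ small enough. Selecting a popular difference $k$ times in succession, we find positive integers $w=(w_0,\dots,w_k)$ such that $u_\omega=w_0+\sum_i\omega_iw_i\in\mathcal U'$ for all $\omega\in\{0,1\}^k$.

Let $\Psi$ be the additive map on integer polynomials that sends a monomial $M=\prod_lM_l(X^{(l)})$ to $\psi_{\mathbf M}$, where $\mathbf M=(M_0(w),\dots,M_n(w))$. By Step 3 and \eqref{invariance},
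\[\Psi(ME_\omega)\equiv\big(\psi_{[u_\omega^3]}-\psi_{[w_0^3]}\big)_{\mathbf M}\equiv0.\]
Applying $\Psi$ to \eqref{null} gives $b\psi_{[a]}\equiv0$ with $a=(w_0\cdots w_k)^e$. Both $a$ and $b$ are invertible modulo $N$, so $\psi\equiv0$.

Consequently $\psi$ agrees on a subset of $\Omega$ of density $U^{-O(1)}$ with some $\sum_lL_l$, where $L_l$ does not depend on $h_l$. Up to a unimodular factor depending only on $h$, the phase $e_N(L_l(h)\theta)$ equals $e_N(L_l(h)(\theta+h_l))$. Thus \eqref{large} and \eqref{cyl} give $\|F\|_{\Box^{n+1}}\ge U^{-O(1)}$. \qed

\section{Weights, moments, majorants}
We now turn to Theorem \ref{th2}. In this section we fix the exponential sums and prove the arithmetic estimates needed later.

\subsection{The exponential sums}
Take $\beta,\eta_1,\dots,\eta_{10}$ from Theorem \ref{th3} with $d=12$, and $c_{12}$ from Lemma \ref{tensor}. Define the absolute constants
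\[\beta'=c_{12}\beta,\quad\sigma=\min\Big(\frac{\beta'}{100},2^{-60}\Big),\quad\eta_{11}=\min\Big(\beta,\frac\sigma7\Big),\quad\kappa=\frac{\sigma\eta_{11}}{40},\quad c=\frac\kappa{1000}.\]
Let $r$ be large in terms of these, and put
\[s_0=\min(s,6r),\qquad K=\{1,\dots,\lfloor r/2\rfloor\},\qquad J=\{1,\dots,s_0\}\setminus K.\]

For $j\notin K$, let $f_j(\theta)$ be the sum of $e(\theta x^3)$ over $x\equiv x_j^*\pmod m$ with $|x/P-\xi_j|\le\tau/2$.

For each $j\in K$, choose powers of two $U_n\in[P^{\eta_n/2},P^{\eta_n}]$ for $1\le n\le11$, and put $Y=P/(U_1\cdots U_{11})$. Let
\[f_j(\theta)=\sum_{y,p_1,\dots,p_{11}}e\big(\theta(yp_1\cdots p_{11})^3\big).\]
Here $y\ne0$, $y\equiv x_j^*\pmod m$, $|y/Y-\xi_j|\le\tau/2$, and $p_n\equiv1\pmod m$ is a prime in $((1-\tau/22)U_n,U_n]$.

All integers that occur satisfy the conditions of Theorem \ref{th2}. Each of them has $O(1)$ representations $yp_1\cdots p_{11}$, even when the $U_n$ are allowed to vary. For $j\in K$ we have $f_j(0)\asymp P(\log P)^{-11}$, and there are $\asymp(\log P)^{11}$ choices of the $U_n$. It therefore suffices to prove, uniformly in these choices, that
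\begin{equation}\label{goal}
\int_{\T^r}\prod_{j=1}^sf_j(\gamma_j(\alpha))\,d\alpha\gg P^{-3r}\prod_{j=1}^sf_j(0).
\end{equation}

Fixing $p_{11}$ and applying Theorem \ref{th3} gives $\|f_j\|_{\Box^{12}}\le P^{1/2-\beta}$ for $j\in K$. By Lemma \ref{tensor},
\begin{equation}\label{Kcut}
\Big\|\bigotimes_{j\in K}f_j\Big\|_{\Box^{12}}\le P^{(1/2-\beta')|K|}.
\end{equation}

We measure the size of $f_j$ by the weight
\[w_j=\frac12+\frac{|f_j|^2}{2\|f_j\|_2^2}.\]
Note that $P\lessapprox\|f_j\|_2^2\ll P$, with $\|f_j\|_2^2\asymp P$ for $j\in J$. Hence $|f_j|^2\ll Pw_j\ll P^2$. The divisor bound for $x^3-y^3=h$ and Hua's estimate $\int|f|^8\lessapprox P^5$ \cite[Lemma 2.5]{Vau97} give
\begin{equation}\label{wfacts}
\hat w_j(0)=1,\qquad0\le\hat w_j(h)\lessapprox P^{-1}\ \ (h\ne0),\qquad\int w_j^2\lessapprox1,\qquad\int w_j^4\lessapprox P.
\end{equation}

Put $v=w_j-1$. Expanding in Fourier series, we have
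\[\|v\|_{U^3}^8=\sum_{\nu\in\Z,\ h\in\Z^3}\ \prod_{\omega\in\{0,1\}^3}\hat v(\nu+\omega\cdot h).\]
Bound three of the factors with $\omega_3=1$ by their supremum, and sum the fourth over $h_3$. This gives
\begin{equation}\label{U3}
\|w_j-1\|_{U^3}^8\le\|\hat v\|_\infty^3\|\hat v\|_1\int v^4\lessapprox P^{-1}.
\end{equation}

\subsection{A moment estimate}
When all exponents are $0$ or $1$, a bound of the following kind is in \cite{BW16}. We also need the exponent $2$. The recursion in the proof is modelled on Samorodnitsky's inequality \cite{Sam}.

\begin{lemma}\label{moment}
Let $1\le r'\le r$ and let $(a_j')$ be a finite family in general position in $\Z^{r'}$. If $e_j\in\{0,1,2\}$ and $\sum e_j\le3r'$, then
\[\int_{\T^{r'}}\prod_jw_j(a_j'\cdot\alpha)^{e_j}\,d\alpha\lessapprox P^{3\sqrt r}.\]
\end{lemma}
\begin{proof}
Let $S=\{x^3:|x|\le P\}$. For a finite set $Z\subset\Z$ we have
\begin{equation}\label{KW}
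\|\1_Z*\1_S\|_2^2\lessapprox P|Z|+P^{1/2}|Z|^{3/2}.
\end{equation}
This estimate is due to Kawada and Wooley \cite{KW}, by a method of Davenport, and it was recently applied to $\ell^p$-improving inequalities in \cite{HY}. We recall the proof.

For $z\in Z$ and $0<|d|\le2P$, let $n(z,d)$ count the $|x|\le P$ with $z+(x+d)^3-x^3\in Z$. Two such elements of $Z$ differ by $3d(x-x')(x+x'+d)$. If they are distinct, they determine $d,x,x',z$ up to $\lessapprox1$ possibilities. Hence $\sum n^2\lessapprox\sum n+|Z|^2$. Since $(\sum n)^2\le4P|Z|\sum n^2$, and the left side of \eqref{KW} is at most $O(P|Z|)+\sum n$, the estimate follows.

Now let $H\ge0$ be integer valued, of size polynomial in $P$, and supported on an interval of length $O(P^3)$. A dyadic decomposition of its values and \eqref{KW} give
\[\|H*\1_S\|_2^2\lessapprox P\|H\|_2^2+P^{1/2}\|H\|_1\|H\|_2.\]
In terms of $\ell(H)=\|H\|_1^2/\|H\|_2^2$, this says $\ell(H*\1_S)\gtrapprox\min(P\ell(H),P^{3/2}\ell(H)^{1/2})$. Apply it twice. Since $1\le\ell(H)\ll P^3$, we get $\ell(H*\1_S*\1_S)\gtrapprox P^2\ell(H)^{1/3}$, that is,
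\begin{equation}\label{twostep}
\|H*\1_S*\1_S\|_2^2\lessapprox P^2\|H\|_2^{2/3}\|H\|_1^{4/3}.
\end{equation}

For $n$ vectors in general position in dimension $r'$, let $\rho$ be the representation function of $\sum_{j\le n}a'_j(x_j^3+y_j^3)$ with $|x_j|,|y_j|\le P$. Put $T(r',n)=P^{-2n}\|\rho\|_2^2$. Apply \eqref{twostep} to the representation function of the first $n-1$ terms on each coset of $\Z a_n'$, and sum by H\"older's inequality. We obtain
\[T(r',n)\lessapprox T(r',n-1)^{1/3}\,T(r'-1,n-1)^{2/3}.\]
The last quantity refers to the images of the vectors modulo $\Q a_n'$, which are again in general position.

We have $T(r',0)=1$ and $T(0,n)\ll P^{2n}$. Let $B_n$ be a binomial random variable with parameters $n$ and $\frac23$. By induction, $T(r',n)\lessapprox P^{3\E(B_n-r')_+}$. If $2n\le3r'+1$, this exponent is at most $1+\sqrt{2n}\le3\sqrt r$.

Finally, the Fourier coefficients of $w_j$ are $\lessapprox$ those of $|f|^2/P$, and all of them are nonnegative. We may therefore replace $w_j$ by $|f|^2/P$. Dividing the indices with $e_j=1$ into two halves and using Cauchy--Schwarz, we reduce to $T(r',n)$ with $2n\le3r'+1$.
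\end{proof}

\subsection{A majorant with small Fourier coefficients}
The weights $w_j$ will suffice for values of $f_j$ below $P^{3/4}$, and Weyl's inequality for values above it. The next lemma covers the transition. It comes from van der Corput differencing, averaged over the step. A factorization of the differencing parameter is also used, for another purpose, in \cite{Eight}.

\begin{lemma}\label{majorant}
For $j\in J$ there is a trigonometric polynomial $\varphi_j$ with nonnegative Fourier coefficients such that
\[0\le\varphi_j\le P^2,\qquad\varphi_j\gtrapprox P^{-3/4}w_j^2,\qquad\hat\varphi_j(0)\lessapprox1,\qquad\hat\varphi_j(h)\lessapprox P^{-3/2}\ \ (h\ne0).\]
\end{lemma}
\begin{proof}
Let $M=P^{1/4}$. Let $\Theta_d(\theta)$ be the sum of $e(\theta((x+d)^3-x^3))$ over those $x$ for which both $x$ and $x+d$ occur in $f_j$. With $p$ running over the primes in $(M,2M]$, put
\[\varphi_j=1+P^{-2}\sum_{1\le q\le2P/M}\Big|\sum_p\Theta_{qp}\Big|^2.\]
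Clearly $1\le\varphi_j\ll P^{5/4}$.

If $|f_j|^2\le20MP$, then $w_j^2\ll P^{1/2}$ and the lower bound is trivial. Suppose that $|f_j|^2>20MP$. Cauchy--Schwarz over the residue classes modulo $p$ gives
\[|f_j|^2\le p\Big(\Theta_0+2\operatorname{Re}\sum_{q\ge1}\Theta_{qp}\Big),\]
and so $\operatorname{Re}\sum_q\Theta_{qp}\gg|f_j|^2/M$. Summing over $p$ and using Cauchy--Schwarz in $q$, we get $\varphi_j\gtrapprox MP^{-3}|f_j|^4\gg P^{-3/4}w_j^2$.

We have $4((x+d)^3-x^3)=d(3z^2+d^2)$ with $z=2x+d$. Apart from the constant term $1$, the coefficient $P^2\hat\varphi_j(h)$ is thus at most the number of solutions of
\[4h=q\big(3(pz^2-p'z'^2)+q^2(p^3-p'^3)\big),\qquad|z|,|z'|\le2P.\]
Once $q,p,p'$ are fixed, so is $n=pz^2-p'z'^2$. There are then $\lessapprox1$ pairs $(z,z')$, unless $p=p'$ and $n=0$. For $p=p'$ this is the divisor bound. For $p\ne p'$ and $n=0$ we must have $z=z'=0$. For $p\ne p'$ and $n\ne0$, the element $pz+z'\sqrt{pp'}$ generates one of $\lessapprox1$ ideals of norm $|pn|$, and each ideal has $O(\log P)$ generators of the permitted size.

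If $h\ne0$, then $q$ divides $4h$ and the exceptional case cannot occur. This gives $\lessapprox M^2=P^{1/2}$ solutions. If $h=0$, there are $\lessapprox P^2+PM$ solutions.
\end{proof}

\subsection{The tail of the fourth moment}
The factor $p_{11}$ was included for the next lemma. The proof uses efficient differencing, as in Vaughan \cite{Vau89} and Wooley \cite{Woo95}.

\begin{lemma}\label{tail}
For $j\in K$ and $E=\{\theta:w_j(\theta)^2>P^\sigma\}$, we have $\int_Ew_j^2\lessapprox P^{-\eta_{11}/4}$.
\end{lemma}
\begin{proof}
Put $V=U_{11}$ and write $f_j(\theta)=\sum_pg(p^3\theta)$, where $p=p_{11}$. Split $f_j=f_p'+f_p''$, where $f_p'$ contains the terms with $p\nmid x$. Then
\[f_j^2=A+\sum_pg(p^3\theta)f_p',\qquad A=\sum_pg(p^3\theta)f_p''.\]
The coefficients of $A$ are nonnegative and bounded by those of $f_j^2$, and their sum is $O(P^2/V)$. Hence $\hat A(0)\ll P$ and $\|A-\hat A(0)\|_2^2\lessapprox P^2/V$. On $E$ the term $\hat A(0)$ is negligible compared with $f_j^2$. Therefore
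\[\int_Ew_j^2\lessapprox V^{-1}+\sum_p\int_EG_pH_p,\qquad G_p=\frac VP|g(p^3\theta)|^2,\quad H_p=\frac{|f_p'|^2}P.\]
As in \eqref{wfacts}, we have $\|G_p\|_2\lessapprox1$, $\|H_p\|_2\lessapprox1$ and $|E|\lessapprox P^{-\sigma}$. The part of $\int_EG_pH_p$ where $G_p\le V^2$ is thus $\lessapprox V^2P^{-\sigma/2}\le V^{-3/2}$.

The function $G_p\1_{G_p>V^2}$ has mean $\lessapprox V^{-2}$, and its frequencies are multiples of $p^3$. There are $O(P^2/V^3)$ pairs $|x|,|y|\le P$ coprime to $p$ with $x^3\equiv y^3\pmod{p^3}$. Consequently
\[\sum_{h\ne0,\ p^3\mid h}\hat H_p(h)^2\lessapprox V^{-3}.\]
By Parseval's identity, the remaining part of the integral is $\lessapprox V^{-2}+V^{-3/2}$. Summing over $p$ gives $\int_Ew_j^2\lessapprox V^{-1/2}$.
\end{proof}

\section{A large value estimate}
From now on $w_j$ and $\varphi_j$ are evaluated at $\gamma_j(\alpha)$, and integrals are over $\T^r$ unless indicated. Put $i=\lfloor\kappa r/2\rfloor$, and fix disjoint subsets $I,J_0$ of $J$ with
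\[|I|=i,\qquad2|K|+|J_0|=3r-3i.\]
We define
\[W=\prod_{j\in K}w_j^2\prod_{j\in I}\varphi_j\prod_{j\in J_0}w_j,\qquad\mathcal L=\Big\{\alpha:\prod_{j\in K}w_j^2>P^{\sigma r}\Big\},\qquad\mu=\prod_{j\in K}\int w_j^2\prod_{j\in I}\int\varphi_j.\]

\begin{proposition}\label{largevalues}
We have $\int_{\mathcal L}W\ll P^{-3i/2+4\sqrt r}$.
\end{proposition}

Since $3i/2\le\kappa r$, this follows by subtracting the estimates in the next two lemmas.

\begin{remark}
The squares on $K$ reduce the number of forms in $W$ to about $5r/2$. This is what allows us to use cut norms of order three, for which \eqref{U3} is available.
\end{remark}

\begin{lemma}\label{total}
We have $\int W=\mu+O(P^{-3i/2+4\sqrt r})$.
\end{lemma}
\begin{proof}
Expand each factor in Fourier series. The integral becomes a sum of nonnegative terms over the tuples $(h_j)$ with $\sum h_ja_j=0$. The zero tuple contributes $\mu$. Any other tuple has at least $r+1$ nonzero entries, and at least $r/2-i$ of them lie in $J_0$.

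Let $I'=\{j\in I:h_j\ne0\}$. Choose $J'\subset J_0$ consisting of $\lfloor\frac32(i-|I'|)\rfloor$ indices with $h_j\ne0$. We bound the contribution of each of the $O(1)$ pairs $(I',J')$. By Lemma \ref{majorant} and \eqref{wfacts}, the product of the coefficients indexed by $I\cup J'$ is
\[\lessapprox P^{-3|I'|/2-|J'|}\le P^{-3i/2+1}.\]
The entries indexed by $I'\cup J'$ are determined by the others, and the others satisfy $\sum h_ja_j=0$ modulo the span of $(a_j)_{j\in I'\cup J'}$. Their total contribution is thus at most an integral as in Lemma \ref{moment}, in dimension $r'=r-|I'|-|J'|$. The sum of its exponents is $3r-3i-|J'|$, which is at most $3r'$ by the choice of $|J'|$. The integral is therefore $\lessapprox P^{3\sqrt r}$.
\end{proof}

\begin{lemma}\label{bulk}
We have $\int_{\T^r\setminus\mathcal L}W\ge\mu-O(P^{-\kappa r})$.
\end{lemma}
\begin{proof}
Let $t=\lfloor r/20\rfloor$ and $B_0=K\cup I$. Partition $J_0$ into blocks $B_1,\dots,B_L$ of size at most $t$, with $L\le42$. Let $W_l$ be the part of the product $W$ indexed by $B_l$. With $T=P^{2\sigma r}$ and $T_l=T^{2^l}$, put
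\[W_0^*=W_0\1_{\T^r\setminus\mathcal L},\qquad W_l^*=W_l\1_{W_l\le T_l}\quad(l\ge1).\]
Then $W_0^*\le T$, and hence $W_0^*\cdots W_{l-1}^*\le T_l/T$.

We prove by induction on $l$ that, for $D\subset B_{l+1}\cup\cdots\cup B_L$ with $|D|<2t$,
\begin{equation}\label{claim}
\int W_0^*\cdots W_l^*\prod_{j\in D}(w_j-1)=\mu\1_{D=\emptyset}+O(P^{-\kappa r}).
\end{equation}
The case $l=L$, $D=\emptyset$ implies the lemma.

\medskip\noindent\textbf{The case $|D|\ge t$.}
We place $B_0,\dots,B_l$, in this order, into three groups, each containing at most $r-|D|$ indices. This is possible. The block $B_0$ fits, and if a later block did not, each group would already contain more than $r-3t\ge17r/20$ indices, whereas there are at most $5r/2+1$ indices in all. By Lemma \ref{vN} with $d=3$ and by \eqref{U3}, the integral is
\[\lessapprox T^{2^{43}}P^{-t/8}\le P^{-r/200}.\]

\medskip\noindent\textbf{The case $|D|<t$ and $l=0$.}
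The forms indexed by $B_0\cup D$ are independent, so the integral equals $\1_{D=\emptyset}\int W_0^*$. We have $w_j^2\ll P^2$ and $|K|\le r/2$. At a point of $\mathcal L$, at least $\sigma r/8$ indices $j\in K$ must therefore satisfy $w_j^2>P^\sigma$. By independence and Lemma \ref{tail},
\[\mu-\int W_0^*=\int_{\mathcal L}W_0\lessapprox P^{-\sigma\eta_{11}r/32},\]
which is $O(P^{-\kappa r})$.

\medskip\noindent\textbf{The case $|D|<t$ and $l\ge1$.}
The forms indexed by $B_l\cup D$ are independent. Replacing $W_l^*$ by $W_l$ thus causes an error of at most
\[\frac{T_l}T\cdot\frac1{T_l}\int W_l^2\cdot\prod_{j\in D}\int|w_j-1|\lessapprox T^{-1}.\]
Now expand $W_l=\sum_{D'\subset B_l}\prod_{j\in D'}(w_j-1)$, and apply \eqref{claim} with $l-1$ and $D\cup D'$ to each term.
\end{proof}

\section{The circle method with $(6-c)r$ variables}
We can now prove \eqref{goal}. For $j\le s_0$, let $\lambda_j\ge0$ be such that $P^{\lambda_j}$ is the least power of two exceeding $w_j$. Then $w_j\asymp P^{\lambda_j}$ and $|f_j|\ll P^{(1+\lambda_j)/2}$. The values of the $\lambda_j$ divide $\T^r$ into $\lessapprox1$ cells. We group the cells into three regions:
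\begin{itemize}
\item[--] $\mathcal A$, where $\sum_{j\in J}\lambda_j\le20\sigma r$;
\item[--] $\mathcal M$, where $\lambda_j\ge\frac23$ for at least $5r$ indices $j\in J$;
\item[--] $\mathcal B$, the complement of $\mathcal A\cup\mathcal M$.
\end{itemize}
We show first that $\mathcal A$ and $\mathcal B$ contribute
\begin{equation}\label{minor}
\lessapprox P^{s-s_0}P^{s_0/2-cr}\le P^{s-3r-cr/2}
\end{equation}
to the integral in \eqref{goal}. This is negligible.

\subsection{Weyl sums of typical size}
The region $\mathcal A$ puts no condition on the indices of $K$. Fix the values $(\lambda_j)_{j\in J}$, and expand $\prod_{j>s_0}f_j$ into $O(P^{s-s_0})$ characters. On the set considered,
\[\prod_{j\in J}|f_j|\ll P^{|J|/2+10\sigma r}.\]
Divide $J$ into twelve groups of at most $r-|K|$ indices. By Lemma \ref{vN} with $D=K$ and by \eqref{Kcut}, each character contributes
\[\ll P^{s_0/2+10\sigma r-\beta'|K|}\le P^{s_0/2-\beta'r/5}.\]
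This proves \eqref{minor} for $\mathcal A$.

\subsection{Weyl sums of intermediate size}
For a cell $\mathcal E\subset\mathcal B$, it suffices to prove that
\begin{equation}\label{cell}
|\mathcal E|\,P^{\frac12\sum_{j\le s_0}\lambda_j}\lessapprox P^{-cr}.
\end{equation}
Let $\lambda$ be the $3r$-th largest of the $\lambda_j$, and put $\Delta=\sum_{j\le s_0}|\lambda_j-\lambda|$.

\medskip\noindent\textbf{The case $\Delta\ge3cr$.}
Let $H$ be a set of $3r$ indices with the largest values of $\lambda_j$. Lemma \ref{moment} gives $|\mathcal E|\lessapprox P^{3\sqrt r-\sum_H\lambda_j}$. Moreover,
\[\frac12\sum_{j\le s_0}\lambda_j-\sum_{j\in H}\lambda_j=\Big(\frac{s_0}2-3r\Big)\lambda-\frac\Delta2\le-\frac32cr.\]
This proves \eqref{cell}, since $r$ is large.

\medskip\noindent\textbf{The case $\Delta<3cr$.}
As $\mathcal E$ is not in $\mathcal A$, we have $6r\lambda+\Delta>20\sigma r$, so $\lambda>3\sigma$. It follows that
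\[\sum_{j\in K}2\lambda_j\ge2|K|\lambda-2\Delta>\tfrac32\sigma r,\]
and hence $\mathcal E\subset\mathcal L$. As $\mathcal E$ is not in $\mathcal M$, at least $r/3$ indices have $\lambda_j<\frac23$. Thus $\lambda\le\frac23+9c\le\frac7{10}$.

By Lemma \ref{majorant}, on $\mathcal E$ we have
\[W\gtrapprox P^{(3r-3i)\lambda+i(2\lambda-3/4)-2\Delta}.\]
Proposition \ref{largevalues} therefore gives
\[|\mathcal E|\lessapprox P^{-3r\lambda+i(\lambda-3/4)+2\Delta+4\sqrt r}.\]
Since $\frac12\sum\lambda_j\le3r\lambda+\Delta$, the left side of \eqref{cell} is $\lessapprox P^{-i/20+9cr+4\sqrt r}$. We have $i/20\ge16cr$, so \eqref{cell} holds.

\subsection{The major arcs}
The rest of the argument is classical. For $\rho\in\Q/\Z$, let $S_j(\rho)$ be the mean value of $e(\rho x^3)$ over $x\equiv x_j^*\pmod m$. Let $v_j(z)$ be the mean value of $e(zt^3)$ over $|t-\xi_j|\le\tau/2$.

The function $S_j$ factors over the primes. It is $O(p^{-l/3})$ when $\rho$ has denominator $p^l$, and $O(p^{-1/2})$ when $l=1$ \cite[Chapters 4 and 7]{Vau97}. Also $v_j(z)\ll(1+|z|)^{-1/3}$. Hence
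\begin{equation}\label{fifth}
\sum_{\rho\in\Q/\Z}|S_j(\rho)|^5<\infty,\qquad\int_\R|v_j(z)|^5\,dz<\infty.
\end{equation}
For $j\notin K$ and $\rho$ of denominator $q$, partial summation gives
\begin{equation}\label{approx}
f_j(\rho+zP^{-3})=f_j(0)S_j(\rho)v_j(z)+O(q(1+|z|)).
\end{equation}

For $j\in J$ let $\mathfrak L_j\subset\T$ be the set where $\lambda_j\ge\frac23$. On this set $|f_j|\gg P^{5/6}$. By Dirichlet's theorem, write $\theta\in\mathfrak L_j$ as $\rho+zP^{-3}$ with $q\le P^{9/4}$ and $q|z|\le P^{3/4}$. Weyl's inequality \cite[Lemma 2.4]{Vau97} gives
\[|f_j(\theta)|\lessapprox P(q^{-1}+P^{-1}+qP^{-3})^{1/4},\]
which forces $q\le P^{3/4}$. The error in \eqref{approx} is then $O(P^{3/4})$, so $|f_j(\theta)|\ll P|S_j(\rho)v_j(z)|$. By \eqref{fifth},
\[\int_{\mathfrak L_j}|f_j|^5\ll P^2.\]
The part of this integral with $q>Q$ or $|z|>Q$ is at most $\varepsilon(Q)P^2$, where $\varepsilon(Q)\to0$ as $Q\to\infty$.

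Let $\mathfrak N(Q)$ be the set of $\alpha=\rho+zP^{-3}$, where $\rho\in(\Q/\Z)^r$ has order at most $Q$ and $|z|\le Q$. If $r$ of the forms $\gamma_j(\alpha)$ have approximations with $q,|z|\le Q'$, then $\alpha\in\mathfrak N(Q)$ for some $Q$ depending on $Q'$.

On $\mathcal M$, fix $5r$ indices with $\gamma_j(\alpha)\in\mathfrak L_j$, and bound the other factors by $f_j(0)$. Apply H\"older's inequality to five groups of $r$ forms. This shows that $\mathcal M\setminus\mathfrak N(Q)$ contributes at most $\varepsilon'(Q)P^{-3r}\prod f_j(0)$, where $\varepsilon'(Q)\to0$.

The set $\mathfrak N(Q)\setminus\mathcal M$ has measure $O_Q(P^{-3r})$, and at each of its points some $f_j$ is $O(P^{5/6})$. Its contribution is negligible for fixed $Q$. It remains to integrate over $\mathfrak N(Q)$.

For $j\in K$ we fix the primes $p_n$ and sum over $y$. The primes are congruent to $1$ modulo $m$ and exceed $Q$, so they do not affect $S_j$. Thus \eqref{approx} holds on $\mathfrak N(Q)$ with an error $o(f_j(0))$, once $v_j(z)$ is replaced by the average $\tilde v_j(z)$ of $v_j(\varrho^3z)$ over
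\[\varrho=\prod_n(p_n/U_n)\in[1-\tau/2,1].\]
Put $\tilde v_j=v_j$ for $j\notin K$, and
\[\mathfrak S=\sum_{\rho\in(\Q/\Z)^r}\prod_jS_j(\gamma_j(\rho)),\qquad\mathfrak J=\int_{\R^r}\prod_j\tilde v_j(\gamma_j(z))\,dz.\]
By \eqref{fifth} and H\"older's inequality on $5r$ indices of $J$, both converge absolutely, uniformly in $P$. Taking $Q$ large and then $P$ large, we obtain
\[\int_{\T^r}\prod_jf_j(\gamma_j(\alpha))\,d\alpha=\big(\mathfrak S\mathfrak J+o(1)\big)P^{-3r}\prod_jf_j(0).\]

The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities of solutions in $x^*+m\Z_p^s$. Each of these sets contains a nonsingular solution, so every factor is positive by Hensel's lemma. Thus $\mathfrak S>0$.

The number $\mathfrak J$ is the value at $0$ of the continuous density of $\sum_ja_jt_j^3$. Here the $t_j$ are independent random variables, and $t_j$ has density at least $1/\tau$ on $[\xi_j-\tau/8,\xi_j+\tau/8]$. Since $\xi$ is a nonsingular solution, the implicit function theorem gives $\mathfrak J\gg1$.

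This proves \eqref{goal}, and with it Theorems \ref{th2} and \ref{th1}. \qed

\begin{thebibliography}{99}
\bibitem{Baker} R. C. Baker, Diagonal cubic equations II, \emph{Acta Arith.} 53 (1989).
\bibitem{BSZ} J. Bourgain, P. Sarnak and T. Ziegler, Disjointness of Moebius from horocycle flows, in \emph{From Fourier Analysis and Number Theory to Radon Transforms and Geometry}, Springer, 2013.
\bibitem{BMW} T. Browning, R. Munshi and V. Y. Wang, Beyond the square-root barrier: cubic forms of Perazzo type, arXiv:2604.19045.
\bibitem{BC} J. Br\"udern and R. J. Cook, On simultaneous diagonal equations and inequalities, \emph{Acta Arith.} 62 (1992).
\bibitem{BW02} J. Br\"udern and T. D. Wooley, Hua's lemma and simultaneous diagonal equations, \emph{Bull. London Math. Soc.} 34 (2002).
\bibitem{BW07} J. Br\"udern and T. D. Wooley, The Hasse principle for pairs of diagonal cubic forms, \emph{Ann. of Math.} 166 (2007).
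\bibitem{BW14} J. Br\"udern and T. D. Wooley, Subconvexity for additive equations: pairs of undenary cubic forms, \emph{J. Reine Angew. Math.} 696 (2014).
\bibitem{BW16} J. Br\"udern and T. D. Wooley, The Hasse principle for systems of diagonal cubic forms, \emph{Math. Ann.} 364 (2016).
\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, A relative Szemer\'edi theorem, \emph{Geom. Funct. Anal.} 25 (2015).
\bibitem{DL} H. Davenport and D. J. Lewis, Simultaneous equations of additive type, \emph{Philos. Trans. Roy. Soc. London Ser. A} 264 (1969).
\bibitem{FH} N. Frantzikinakis and B. Host, Higher order Fourier analysis of multiplicative functions and applications, \emph{J. Amer. Math. Soc.} 30 (2017).
\bibitem{Gowers} W. T. Gowers, A new proof of Szemer\'edi's theorem, \emph{Geom. Funct. Anal.} 11 (2001).
\bibitem{HY} L. Huang and Y. Yu, Sharp discrete fractional integrals and improving estimates for cubic averages, arXiv:2612.30128.
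\bibitem{Katai} I. K\'atai, A remark on a theorem of H. Daboussi, \emph{Acta Math. Hungar.} 47 (1986).
\bibitem{KW} K. Kawada and T. D. Wooley, Relations between exceptional sets for additive problems, \emph{J. London Math. Soc.} 82 (2010).
\bibitem{Manners} F. Manners, True complexity and iterated Cauchy--Schwarz, arXiv:2109.05731.
\bibitem{Peluse} S. Peluse, Bounds for sets with no polynomial progressions, \emph{Forum Math. Pi} 8 (2020).
\bibitem{PP} S. Peluse and S. Prendiville, Quantitative bounds in the nonlinear Roth theorem, \emph{Invent. Math.} 238 (2024).
\bibitem{Sam} A. Samorodnitsky, An upper bound on $\ell_q$ norms of noisy functions, \emph{IEEE Trans. Inform. Theory} 66 (2020).
\bibitem{Eight} \emph{Sums of eight cubes of primes}, preprint, arXiv:2612.20713.
\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{Vau89} R. C. Vaughan, A new iterative method in Waring's problem, \emph{Acta Math.} 162 (1989).
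\bibitem{Vau97} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge University Press, 1997.
\bibitem{VW} E. Viola and A. Wigderson, Norms, XOR lemmas, and lower bounds for polynomials and protocols, \emph{Theory Comput.} 4 (2008).
\bibitem{Woo95} T. D. Wooley, Breaking classical convexity in Waring's problem: sums of cubes and quasi-diagonal behaviour, \emph{Invent. Math.} 122 (1995).
\bibitem{Woo23} T. D. Wooley, Rational lines on diagonal hypersurfaces and subconvexity via the circle method, arXiv:2305.05071.
\end{thebibliography}
\end{document}
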